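\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{conj}{Conjecture}
\newcommand{\Ex}{{\sf E}}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}}

\begin{document}
\title[Random polynomials and $p$-Sidon sets]{Lower estimates for random polynomials and the $\Lambda(q)$ property of $p$-Sidon sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
I consider sets of characters on which every random polynomial with $n$ terms has expected uniform norm at least $cn^{1/p}$. For $p<4/3$ this lower estimate is shown to be equivalent to the inequality $\|f\|_q\le Cq^{p/(4-2p)}\|f\|_2$ for all polynomials with spectrum in the set. In particular, every $p$-Sidon set with $p<4/3$ is a $\Lambda(q)$-set for all $q$. For $4/3\le p<2$ the inequality is proved up to a factor $\exp(C(\log\log N)^2)$, where $N$ is the number of terms of $f$.
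\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a compact Abelian group with Haar probability measure $\mu$. Its dual group $\Gamma$ is written additively, and $e_a$ is the character corresponding to $a\in\Gamma$. This paper concerns the random polynomials
\[
F_B(\omega,x):=\sum_{a\in B}r_a(\omega)e_a(x),
\]
where $B\subset\Gamma$ is finite and the $r_a$ are independent Rademacher variables. The question is what a lower estimate for $\Ex\|F_B\|_\infty$ implies about individual, non-random polynomials with the same spectrum.

If $|B|=n$, then $\sqrt n\le\Ex\|F_B\|_\infty\le n$. Salem and Zygmund~\cite{sz} found the order $\sqrt{n\log n}$ for the first $n$ trigonometric functions, and Marcus and Pisier~\cite{mp} determined the order for arbitrary sets of characters in terms of metric entropy. Kashin and Tzafriri~\cite{kt} extended the lower bound $c\sqrt{n\log n}$ to orthonormal systems bounded in $L_3$. Grigoriev~\cite{gr} extended it to a class of systems normalized in $L_1$. He also obtained lower bounds for the {\it integral-uniform norm}
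\[
\|f\|_{m,\infty}:=\int_{G^m}\max_{1\le j\le m}|f(x_j)|\,d\mu(x_1)\dots d\mu(x_m).
\]

For thin spectra the lower estimate improves by a power of $n$. Let $1\le p<2$. We say that $E\subset\Gamma$ satisfies condition {\bf(R$_p$)} if, for some constant $M$,
\begin{itemize}
\item[\bf(R$_p$)] \quad $\Ex\|F_B\|_\infty\ge M^{-1}|B|^{1/p}$ \ for every finite $B\subset E$.
\end{itemize}
An {\it $E$-polynomial} is a finite linear combination of the $e_a$, $a\in E$. The set $E$ is {\it $p$-Sidon} if $\|\hat f\|_{\ell_p}\le M\|f\|_\infty$ for all $E$-polynomials. It is {\it $p$-Rider} if this holds after $\|f\|_\infty$ is averaged over all changes of sign of the coefficients. Either property implies {\bf(R$_p$)}. Finally, $E$ is a {\it $\Lambda(q)$-set}, $q>2$, if $\|f\|_q\le C\|f\|_2$ for all $E$-polynomials.

For $p=1$ the question is answered by the results of Rudin~\cite{ru}, Rider~\cite{ri} and Pisier~\cite{p1,p2}.

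\head{Theorem A.} {\it The following are equivalent: $E$ is a Sidon (that is, $1$-Sidon) set; $E$ satisfies {\bf(R$_1$)}; $\|f\|_q\le C\sqrt q\,\|f\|_2$ for all $E$-polynomials $f$ and all $q\ge2$.}

\medskip
The group structure is essential here. Bourgain and Lewko~\cite{bl} showed that Theorem~A fails for general bounded orthonormal systems.

For $p>1$ the available substitute is due to Bo\.zejko and Pytlik~\cite{bp} and Edwards and Ross~\cite{er}. Rodr\'\i guez-Piazza~\cite{rp} obtained it for $p$-Rider sets.

\head{Theorem B.} {\it If $E$ is $p$-Sidon, then $\|f\|_q\le C\sqrt q\,\|\hat f\|_{\ell_s}$ for all $E$-polynomials $f$ and all $q\ge2$, where $s=2p/(3p-2)$.}

\medskip
For a polynomial with $N$ terms this gives $\|f\|_q\le C\sqrt q\,N^{1-1/p}\|f\|_2$, so it does not give the $\Lambda(q)$ property. The question whether $p$-Sidon sets are $\Lambda(q)$-sets dates from the first work on these sets (see \cite{er,blei}). To my knowledge it has remained open for every $p>1$. The answer is known for subsets of a fixed finite sum of independent sets, by the work of Bonami~\cite{bo} and Blei~\cite{blei}. If such a subset has combinatorial dimension $D$, then $p=2D/(D+1)$ and the $\Lambda(q)$ constants grow like $q^{D/2}$. Those proofs use the coordinates of the sum, which a general $p$-Sidon set does not have.

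Our main result extends the Rudin--Pisier part of Theorem~A to $p<4/3$, with the exact exponent and with no structural assumption. Whenever $p$ is given, put
\[
D:=\frac p{2-p},\qquad\text{so that}\qquad \frac1p=\frac12+\frac1{2D}.
\]

\begin{thm}\label{t1}
Let $1\le p<4/3$ and $E\subset\Gamma$. The following are equivalent.
\begin{itemize}
\item[\bf(a)] $E$ satisfies {\bf(R$_p$)}.
\item[\bf(b)] There is $C$ such that $\|f\|_q\le Cq^{D/2}\|f\|_2$ for all $E$-polynomials $f$ and all $q\ge2$.
\item[\bf(c)] There is $C$ such that $\|f\|_{m,\infty}\le C(1+\log m)^{D/2}\|f\|_2$ for all $E$-polynomials $f$ and all $m\ge1$.
\end{itemize}
\end{thm}

\begin{cor}\label{c1}
Every $p$-Sidon set and every $p$-Rider set with $p<4/3$ is a $\Lambda(q)$-set for all $q<\infty$.
\end{cor}

The new implication is {\bf(a)}$\Rightarrow${\bf(b)}. The other two are standard and hold for all $p<2$. In the remaining range of $p$ I do not obtain the $\Lambda(q)$ property. However, the power of $N$ coming from Theorem~B can be replaced by a factor smaller than any power.

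\begin{thm}\label{t2}
Let $1\le p<2$ and let $E$ satisfy {\bf(R$_p$)}. Then for every $E$-polynomial $f$ with at most $N$ terms and every $q\ge2$,
\[
\|f\|_q\le q^{D/2}\exp\big(C\log^2(2+\log N)\big)\|f\|_2,
\]
where $C$ depends only on $p$ and $M$.
\end{thm}

Section~\ref{aux} collects auxiliary statements. In Section~\ref{s3} we prove an inequality for the overlap of a distribution on $\Gamma$ with its shifts and deduce Theorem~\ref{t1}. Section~\ref{s4} combines this inequality with an entropy argument to prove Theorem~\ref{t2}. In Section~\ref{s5} we show that Theorem~B holds with every $s<2$ (with $q^{D/2}$ in place of $\sqrt q$), derive an inverse theorem for additive energy, and discuss what remains open.

\section{Auxiliary Results}\label{aux}

Logarithms are natural unless a base is shown. In the proofs, $C$ denotes absolute constants and $C_D$ denotes constants depending only on $D$, unless stated otherwise.

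\head{Large Fourier Coefficients.}
Condition {\bf(R$_p$)} will be used only through the following property, in which $D\ge1$ and $L>0$ are parameters.
\begin{itemize}
\item[\bf(S)] If $0\le\nu\le e^h$, $\int\nu\,d\mu=1$ and $0<\rho\le1$, then
\[
\#\{a\in E:|\hat\nu(a)|\ge\rho\}\le L\Big(\frac{1+h}{\rho^2}\Big)^D.
\]
\end{itemize}
Since $\nu$ is real, {\bf(S)} passes from $E$ to $-E$.

A set is {\it dissociated} if no non-trivial combination of its elements with coefficients $0,\pm1$ vanishes. Let $\dim B$ be the largest size of a dissociated subset of $B$. Rudin's inequality states that $\|f\|_q\le C\sqrt q\,\|f\|_2$ for $q\ge2$ if the spectrum of $f$ is dissociated (see \cite{ru} and \cite[\S4.5]{tv}).

\begin{lem}\label{l1}
{\rm(i)} Condition {\bf(R$_p$)} implies {\bf(S)} with $D=p/(2-p)$ and $L=(CM^2)^D$.

{\rm(ii)} If $|B|\le\Theta(1+\dim B)^D$ for all finite $B\subset E$, then {\bf(S)} holds with $L=C^D\Theta$.
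\end{lem}

\head{Distributions and Their Shifts.}
By a {\it distribution} we mean a finitely supported probability measure $P$ on $\Gamma$. Put
\[
\Psi_P:=\sum_z\sqrt{P(z)}\,e_z,\qquad
\phi_\alpha(P,a):=\sum_zP(z)^{1-\alpha}P(z+a)^\alpha\quad(0<\alpha<1).
\]
Then $|\Psi_P|^2$ is a probability density on $G$, and its Fourier coefficient at $a$ equals $\phi_{1/2}(P,a)$.

We say that $P$ has {\it order} $h\ge1$ if
\begin{equation}\label{order}
\|\Psi_P\|_{4K}\le(2K)^h\qquad\text{for all }K=1,2,\dots.
\end{equation}
A distribution with at most $e^h$ atoms has order $h$, since then $\|\Psi_P\|_\infty\le e^{h/2}$.

For $t>0$ put
\[
g(P,a,t):=\sum_z\min\{P(z),\,P(z+a)/t\}.
\]
This is the largest mass of a measure $u\ge0$ such that $u(z)\le P(z)$ and $tu(z)\le P(z+a)$ for all $z$. It is continuous and non-increasing in $t$, and it does not exceed $1/t$. We write $P^{*K}$ for the $K$-th convolution power.

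\begin{lem}\label{l2}
Let $0<t\le1$ and let $K$ be a positive integer. If $g(P,a,t)\ge1/K$, then $g(P^{*K},a,t)\ge1/6$.
\end{lem}

The next lemma reduces moments of polynomials to overlaps.

\begin{lem}\label{l3}
Let $A\subset\Gamma$ be finite, let $f$ be an $A$-polynomial with $\|f\|_2=1$, and put $F:=\sum_{a\in A}|\hat f(a)|(e_a+e_{-a})$. For an integer $r\ge1$ let $\lambda:=\|F\|_{2r}$. Then $\|f\|_{2r}\le\lambda$, and there is a distribution $P$ with at most $(2|A|+1)^r$ atoms such that
\[
\lambda^2\le16\sum_{a\in A}\phi_{1/2}(P,a)^2,\qquad
\|\Psi_P\|_{4K}\le2\big(\|F\|_{4Kr}/\lambda\big)^r\quad(K\ge1).
\]
\end{lem}

\head{Remark on Lemmas \ref{l1}--\ref{l3}.}
Lemma~\ref{l1} is not new. Part (i) is the usual averaging over translations from the theory of Sidon sets (compare \cite{ri,mp,rp}), and part (ii) is Chang's lemma~\cite{ch}. Lemmas~\ref{l2} and~\ref{l3} are elementary. The point of Lemma~\ref{l2} is that the ratio $t$ does not deteriorate.

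\head{Proof of Lemma \ref{l1}.}
Put $q=2+h$. By H\"older's inequality, $|\int f\nu\,d\mu|\le e\|f\|_q$ for every $f$. Let $B$ be a finite subset of $\{a\in E:|\hat\nu(a)|\ge\rho\}$.

(i) For each choice of signs pick $x_\omega\in G$ and $|\zeta_\omega|=1$ such that $\zeta_\omega F_B(\omega,x_\omega)=\|F_B(\omega,\cdot)\|_\infty$. The numbers $c_a:=\Ex[\zeta_\omega r_ae_a(x_\omega)]$ satisfy $\sum_{a\in B}|c_a|\ge|B|^{1/p}/M$. Choose $|b_a|=1$ so that $b_ac_a\int e_a\nu\,d\mu\ge0$, and put
\[
f(x):=\sum_{a\in B}b_ac_ae_a(x)=\Ex\Big[\zeta_\omega\sum_{a\in B}r_ab_ae_a(x_\omega+x)\Big].
\]
Translation invariance and Khinchin's inequality give $\|f\|_q\le C\sqrt{q|B|}$. Hence
\[
\rho|B|^{1/p}/M\le\int f\nu\,d\mu\le C\sqrt{q|B|},
\]
which is the required bound for $|B|$.

(ii) Let $B'\subset B$ be dissociated and take $f=\sum_{a\in B'}b_ae_a$ with suitable $|b_a|=1$. Rudin's inequality gives $\rho|B'|\le C\sqrt{q|B'|}$. Thus $1+\dim B\le C(1+h)/\rho^2$. \qed

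\head{Proof of Lemma \ref{l2}.}
Scale down the measure $\min\{P(z),P(z+a)/t\}$ to a measure $u$ of mass $1/(2K)$, and put $u'(z):=tu(z-a)$. Then $u\le P/2$ and $u'\le P/2$. So $v:=P-u-u'$ is non-negative, and its mass is at least $1-1/K$ because $t\le1$. Expanding $(u+u'+v)^{*K}$ we get
\[
Ku*v^{*(K-1)}\le P^{*K},\qquad Ku'*v^{*(K-1)}\le P^{*K}.
\]
Thus $w:=Ku*v^{*(K-1)}$ satisfies $w(z)\le P^{*K}(z)$ and $tw(z)\le P^{*K}(z+a)$. Its mass is at least $\frac12(1-1/K)^{K-1}\ge1/(2e)>1/6$. \qed

\head{Proof of Lemma \ref{l3}.}
The function $F$ is real and $\hat F\ge|\hat f|$. Therefore $\|f\|_{2r}\le\lambda$, and all moments $\int F^k d\mu$ are non-negative.

The polynomial $W:=F^{r-1}(F+\lambda)$ has non-negative coefficients and at most $(2|A|+1)^r$ terms. It satisfies $\lambda^r\le\|W\|_2\le2\lambda^r$ and $\|W\|_{4K}\le2\|F\|_{4Kr}^r$. Define $P$ by $\Psi_P=W/\|W\|_2$. The second inequality of the lemma follows at once. Moreover, $\int FW^2d\mu\ge2\lambda\int F^{2r}d\mu=2\lambda^{2r+1}$, so
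\[
\frac\lambda2\le\int F|\Psi_P|^2d\mu=2\sum_{a\in A}|\hat f(a)|\,\phi_{1/2}(P,a).
\]
The Cauchy--Schwarz inequality gives the first inequality. \qed

\head{Minoration for Rademacher Sums.}
For the converse part of Theorem~\ref{t1} we need Talagrand's version of Sudakov's inequality \cite[\S6.4]{ta}.

\begin{prop}\label{sud}
Let $y_1,\dots,y_k\in[-1,1]^n$ have pairwise Euclidean distances at least $\delta$. Then $\Ex\max_j\sum_ir_iy_{j,i}\ge c\min\{\delta\sqrt{\log k},\,\delta^2\}$ with an absolute constant $c>0$.
\end{prop}

\section{Proof of Theorem \ref{t1}}\label{s3}

We deduce Theorem~\ref{t1} from the following statement, which holds for all $D\ge1$ and is also the basis of Theorem~\ref{t2}.

\head{Theorem \ref{t1}$'$.}
{\it Let $E$ satisfy {\bf(S)}, and let $0<\alpha\le1/2$ and $\alpha D<1$. Then every distribution $P$ of order $h$ satisfies}
\[
\sum_{a\in E}\phi_\alpha(P,a)^{1/\alpha}\le C(D,\alpha)\,Lh^D.
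\]

\head{Deduction of Theorem \ref{t1}.}
{\bf(a)}$\Rightarrow${\bf(b)}. By Lemma~\ref{l1}, {\bf(S)} holds. Since $p<4/3$, we have $D<2$, so $\alpha=1/2$ is admissible in Theorem~\ref{t1}$'$.

Let $f$ be an $E$-polynomial with $\|f\|_2=1$, and let $F$ be as in Lemma~\ref{l3}. As $F$ is bounded, some integer $r\ge1$ maximizes $\|F\|_{2r}/r^{D/2}$. For this $r$ we have $\|F\|_{4Kr}\le(2K)^{D/2}\|F\|_{2r}$ for all $K\ge1$. So the distribution given by Lemma~\ref{l3} has order $1+rD/2$, and Theorem~\ref{t1}$'$ yields $\|F\|_{2r}^2\le C_DLr^D$. By the choice of $r$, the same bound holds for every $r$. Hence
\begin{equation}\label{sharp}
\|f\|_q\le C_D\sqrt L\,q^{D/2}\|f\|_2\qquad(q\ge2)
\end{equation}
whenever {\bf(S)} holds with $D<2$.

{\bf(b)}$\Rightarrow${\bf(c)}. Use $\|f\|_{m,\infty}\le m^{1/q}\|f\|_q$ with $q=2+\log m$.

{\bf(c)}$\Rightarrow${\bf(a)}. Here constants may depend on $p$ and on the constant in {\bf(c)}. Let $B\subset E$ with $|B|=n$. Since $\|F_B\|_\infty\ge\sqrt n$, we may assume that $n$ is large. Put
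\[
f:=\sum_{a\in B}e_a,\qquad U:=\{x:\operatorname{Re}f(x)\ge n/2\},\qquad m:=\lceil1/\mu(U)\rceil.
\]
Then $\|f\|_{m,\infty}\ge\frac n2\big(1-(1-\mu(U))^m\big)\ge n/4$. So {\bf(c)} gives $\log(1/\mu(U))\ge cn^{1/D}$.

The vectors $y_x:=(\operatorname{Re}e_a(x),\operatorname{Im}e_a(x))_{a\in B}\in[-1,1]^{2n}$ satisfy $|y_x-y_{x'}|\le\sqrt n$ exactly when $x-x'\in U$. Hence a maximal family of them with pairwise distances greater than $\sqrt n$ has at least $1/\mu(U)$ members. By Proposition~\ref{sud},
\[
2\Ex\|F_B\|_\infty\ge c\min\{n^{1/2+1/(2D)},n\}=cn^{1/p}.\qed
\]

\medskip
The idea of the proof of Theorem~\ref{t1}$'$ is as follows. Condition {\bf(S)} controls only large Fourier coefficients, whereas the numbers $\phi_{1/2}(P,a)$ may all be very small. We pass to a convolution power $R$ of $P$ at which the overlaps have nearly stopped growing. We then condition a sample from $R$ on its sum with an independent copy. The resulting distributions have coefficients of constant size, and {\bf(S)} applies to them. Conditioning on an independent sum is a device of entropic additive combinatorics; see Tao~\cite{tao} and Gowers, Green, Manners and Tao~\cite{ggmt}.

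\head{Proof of Theorem \ref{t1}$'$.}
Fix a finite set $A\subset E$. Let $t_K(a)$ be the largest $t\in(0,1]$ such that $g(P^{*K},a,t)\ge1/6$, and put $t_K(a)=0$ if there is no such $t$. Set $\Sigma_K:=\sum_{a\in A}t_K(a)$. In Steps 1--4 we prove that
\begin{equation}\label{key}
\Sigma_K\le C_DL\,\big(hK\log(2K)\big)^D\qquad\text{for all }K\ge1.
\end{equation}

\head{Step 1.}
Since $\Sigma_K\le|A|$, some $K$ maximizes $\Sigma_K/(K\log(2K))^D$. It suffices to prove~\eqref{key} for this $K$. Write
\[
R:=P^{*K},\qquad R_2:=R*R,\qquad t(a):=t_K(a).
\]
By maximality, $\Sigma_{144K}\le C_1\Sigma_K$ with $C_1:=(144\cdot9)^D$. Therefore the set
\[
A':=\{a\in A:\ t(a)>0,\ \ t_{144K}(a)\le2C_1t(a)\}
\]
satisfies $\sum_{a\in A'}t(a)\ge\Sigma_K/2$.

Put $C_2:=216\,C_1$. We claim that
\begin{equation}\label{slow}
g\big(R_2,a,C_2t(a)\big)<1/72\qquad\text{for all }a\in A'.
\end{equation}
Suppose this fails for some $a\in A'$. The bound $g(\cdot,\cdot,t)\le1/t$ gives $C_2t(a)\le72$, so $t':=3C_1t(a)\le1$. Also $g(R_2,a,t')\ge1/72$ by monotonicity. Since $R_2^{*72}=P^{*144K}$, Lemma~\ref{l2} gives $t_{144K}(a)\ge3C_1t(a)$. This contradicts $a\in A'$.

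\head{Step 2.}
For $a\in A'$ put
\[
u_a(z):=\min\{R(z),R(z+a)/t(a)\},\qquad w_a(\sigma):=(u_a*u_a)(\sigma-a).
\]
The mass of $u_a$ is at least $1/6$, so the mass of $w_a$ is at least $1/36$. From $u_a(z)\le R(z)$ and $t(a)u_a(z)\le R(z+a)$ we get
\begin{equation}\label{wa}
w_a(\sigma)\le R_2(\sigma-a),\qquad t(a)w_a(\sigma)\le R_2(\sigma).
\end{equation}
In particular, $w_a$ vanishes outside the support of $R_2$. For $\sigma$ in that support define
\[
B(\sigma):=\{a\in A':\ R_2(\sigma)\le C_2t(a)w_a(\sigma)\}.
\]
If $a\in A'\setminus B(\sigma)$, then
\[
w_a(\sigma)\le\min\big\{R_2(\sigma-a),\ R_2(\sigma)/(C_2t(a))\big\}.
\]
By~\eqref{slow}, for a fixed $a$ such $\sigma$ carry less than $1/72$ of the mass of $w_a$. So the $\sigma$ with $a\in B(\sigma)$ carry at least $1/72$. Using the second inequality in~\eqref{wa}, we obtain
\begin{equation}\label{many}
\sum_\sigma R_2(\sigma)|B(\sigma)|\ge\sum_{a\in A'}t(a)\sum_{\sigma:\,a\in B(\sigma)}w_a(\sigma)\ge\frac{\Sigma_K}{144}.
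\end{equation}

\head{Step 3.}
For $\sigma$ in the support of $R_2$ consider the distribution
\[
P_\sigma(z):=\frac{R(z)R(\sigma-z)}{R_2(\sigma)}
\]
and the density $\nu_\sigma:=|\Psi_{P_\sigma}|^2$. For $a\in A'$ we have $\sqrt{R(z)R(z+a)}\ge\sqrt{t(a)}\,u_a(z)$. Applying this at the points $z$ and $\sigma-a-z$ gives
\begin{align*}
\hat\nu_\sigma(a)&=\frac1{R_2(\sigma)}\sum_z\sqrt{R(z)R(z+a)}\,\sqrt{R(\sigma-a-z)R(\sigma-z)}\\
&\ge\frac{t(a)w_a(\sigma)}{R_2(\sigma)}.
\end{align*}
Hence $\hat\nu_\sigma(a)\ge1/C_2$ for all $a\in B(\sigma)$.

Define $h_\sigma\ge0$ by $e^{h_\sigma}=\big(\sum_z\sqrt{P_\sigma(z)}\big)^2$. Then $\nu_\sigma\le e^{h_\sigma}$, and {\bf(S)} gives
\begin{equation}\label{few}
|B(\sigma)|\le LC_2^{2D}(1+h_\sigma)^D.
\end{equation}

\head{Step 4.}
A sum of squares of non-negative numbers is at most the square of their sum, so $\sqrt R\le(\sqrt P)^{*K}$ pointwise. By Parseval's identity and~\eqref{order},
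\[
\sum_\sigma R_2(\sigma)e^{h_\sigma}=\sum_\sigma\big((\sqrt R*\sqrt R)(\sigma)\big)^2
\le\|\Psi_P\|_{4K}^{4K}\le e^{h_*},
\]
where $h_*:=4hK\log(2K)\ge1$. Thus the $R_2$-measure of $\{\sigma:h_\sigma>h_*+y\}$ is at most $e^{-y}$ for every $y\ge0$. It follows that
\[
\sum_\sigma R_2(\sigma)(1+h_\sigma)^D\le C_Dh_*^D.
\]
Together with \eqref{many} and~\eqref{few}, this proves~\eqref{key}.

\head{Step 5.}
On the probability space $(\Gamma,P)$ consider the function
\[
\xi_a(z):=\min\{1,\,P(z+a)/P(z)\}.
\]
Let $\xi_a^*$ be its non-increasing rearrangement on $(0,1)$, chosen so that $P\{\xi_a\ge\xi_a^*(y)\}\ge y$. Put $S_a:=\sum_zP(z)\xi_a(z)^\alpha=\int_0^1\xi_a^*(y)^\alpha dy$.

If $\xi_a^*(y)>0$, then $g(P,a,\xi_a^*(y))\ge y$. So Lemma~\ref{l2} gives $\xi_a^*(y)\le t_{\lceil1/y\rceil}(a)$. By Minkowski's inequality in $\ell_{1/\alpha}$ and~\eqref{key},
\begin{equation}\label{int}
\Big(\sum_{a\in A}S_a^{1/\alpha}\Big)^\alpha\le\int_0^1\Sigma_{\lceil1/y\rceil}^\alpha\,dy
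\le(C_DLh^D)^\alpha\int_0^1\Big(\frac{\log(4/y)}y\Big)^{\alpha D}dy.
\end{equation}
The last integral is finite because $\alpha D<1$. The same estimate holds for the numbers $S_{-a}$, since $-E$ satisfies {\bf(S)}.

In the sum defining $\phi_\alpha(P,a)$, the terms with $P(z+a)\le P(z)$ contribute at most $S_a$. For the other terms, $\alpha\le1/2$ implies
\[
P(z)^{1-\alpha}P(z+a)^\alpha\le P(z+a)^{1-\alpha}P(z)^\alpha,
\]
so they contribute at most $S_{-a}$. Hence $\phi_\alpha(P,a)\le S_a+S_{-a}$. As $A\subset E$ was an arbitrary finite set, Theorem~\ref{t1}$'$ is proved. \qed

\section{Proof of Theorem \ref{t2}}\label{s4}

By Lemma~\ref{l1}, it suffices to prove the following.

\head{Theorem \ref{t2}$'$.}
{\it Let $A\subset\Gamma$ have $N$ elements and satisfy {\bf(S)} with some $D\ge1$. Then for all $A$-polynomials $f$ and all $q\ge2$,}
\[
\|f\|_q\le\sqrt L\,q^{D/2}\exp\big(C_D\log^2(2+\log N)\big)\|f\|_2.
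\]

When $D\ge2$, Theorem~\ref{t1}$'$ applies only for $\alpha<1/D$, while Lemma~\ref{l3} calls for $\alpha=1/2$. We express both quantities through entropy and pass from one to the other in about $\log\log N$ stages.

All random variables in this section take finitely many values. We write $H$ for Shannon entropy and $I$ for mutual information, and put $Q:=\log(2N+1)$. For $\kappa\ge0$ and $h\ge1$ define
\[
V_\kappa(h):=\sup\big\{H(X\,|\,X+Z)-(1+\kappa)I(X;Z)\big\}.
\]
The supremum is over all pairs $(X,Z)$ in which $X$ takes values in $A$ and $Z$ takes at most $e^h$ values in $\Gamma$. Since $I(X;Z)\le H(X)\le Q$,
\begin{equation}\label{triv}
0\le V_\kappa(h)\le Q,\qquad V_0(h)\le V_\kappa(h)+\kappa Q.
\end{equation}
For any such pair and any further random variable $W$, averaging over the values of $W$ gives
\begin{equation}\label{cond}
H(X\,|\,X+Z,W)-(1+\kappa)I(X;Z\,|\,W)\le V_\kappa(h).
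\end{equation}

\head{Step 1.}
We show that every distribution $P$ with at most $e^h$ atoms satisfies
\begin{equation}\label{v0}
\Phi:=\sum_{a\in A}\phi_{1/2}(P,a)^2\le e^{V_0(h)}.
\end{equation}
Assume $\Phi>0$ and put $\pi(a):=\phi_{1/2}(P,a)^2/\Phi$. Let $(X,Z)$ take the value $(a,z)$ with probability $\sqrt{\pi(a)P(z)P(z+a)/\Phi}$; these numbers sum to~$1$. Cross-entropy dominates entropy, so
\begin{align*}
2H(X,Z)&=\log\Phi-\Ex\log\pi(X)-\Ex\log P(Z)-\Ex\log P(X+Z)\\
&\ge\log\Phi+H(X)+H(Z)+H(X+Z).
\end{align*}
This rearranges to $\log\Phi\le H(X\,|\,X+Z)-I(X;Z)$.

\head{Step 2.}
Next we show that
\begin{equation}\label{vd}
V_D(h)\le D\log h+\log L+C_D\qquad\text{for }h\ge Q.
\end{equation}
Take an admissible pair $(X,Z)$ and let $P$ be the average of the laws of $Z$ and $X+Z$. It has at most $e^{2h}$ atoms, so it has order $2h$. Put $\alpha:=1/(2+D)$, and let $P_a$ be the law of $Z$ given $X=a$. By Jensen's inequality,
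\[
\log\phi_\alpha(P,a)\ge\sum_zP_a(z)\log\frac{P(z)^{1-\alpha}P(z+a)^\alpha}{P_a(z)}.
\]
The measure $P$ dominates half of the law of $Z$ and half of the law of $X+Z$. Averaging over $a$ therefore gives
\[
\Ex\log\phi_\alpha(P,X)\ge-(1-\alpha)I(X;Z)-\alpha I(X;X+Z)-\log2.
\]
Another application of Jensen's inequality, followed by Theorem~\ref{t1}$'$, gives
\[
H(X)+\frac1\alpha\Ex\log\phi_\alpha(P,X)\le\log\sum_{a\in A}\phi_\alpha(P,a)^{1/\alpha}\le\log(C_DLh^D).
\]
Since $(1-\alpha)/\alpha=1+D$, these two estimates imply~\eqref{vd}.

\head{Step 3.}
In Steps 3 and 4 we prove that, for $\kappa>0$, $h\ge1$ and $h':=128Qh$,
\begin{equation}\label{rec}
\begin{split}
V_\kappa(h)\le V_{2\kappa}(h')&+63\big[V_\kappa(h')-V_\kappa(h)\big]\\
&+\tfrac14\big[V_{\kappa/2}(h)-V_\kappa(h)\big]+129.
\end{split}
\end{equation}
Choose an admissible pair $(X,Z)$ for which $J:=H(X\,|\,X+Z)$ and $I_0:=I(X;Z)$ satisfy $J-(1+\kappa)I_0\ge V_\kappa(h)-1$. Testing $V_{\kappa/2}(h)$ with the same pair gives
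\begin{equation}\label{i0}
\kappa I_0\le2\big[V_{\kappa/2}(h)-V_\kappa(h)+1\big].
\end{equation}

Put $s:=\lceil h\rceil$ and $\ell:=64s$, so that $h\le\ell$ and $N^\ell\le e^{h'}$. We construct a Markov chain, starting from $Z_0$ distributed as $Z$. For $i=1,\dots,\ell$:
\begin{itemize}
\item draw $X_i$ from the law of $X$ given $Z=Z_{i-1}$;
\item draw $Y_i$ from the law of $X$ given $X+Z=X_i+Z_{i-1}$;
\item put $Z_i:=Z_{i-1}+X_i-Y_i$.
\end{itemize}
Both $(X_i,Z_{i-1})$ and $(Y_i,Z_i)$ are distributed as $(X,Z)$, and the chain is reversible. In particular, ${\bf X}:=(X_1,\dots,X_\ell)$ and ${\bf Y}:=(Y_1,\dots,Y_\ell)$ have the same entropy. Write $X_{<i}:=(X_1,\dots,X_{i-1})$. Since $H(X_i\,|\,X_{<i})\ge H(X\,|\,Z)$,
\begin{equation}\label{tc}
T:=\ell H(X)-H({\bf X})\le\ell I_0.
\end{equation}
The sum $S:=X_1+\dots+X_\ell$ is determined by ${\bf Y}$, $Z_0$ and $Z_\ell$. Therefore
\begin{align*}
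H({\bf X}\,|\,S)&\ge H({\bf X},{\bf Y}\,|\,Z_0)-H({\bf Y})-H(Z_\ell)\\
&\ge\ell\big(H(X)-I_0+J\big)-\big(\ell H(X)-T\big)-h.
\end{align*}
With \eqref{tc} and $h\le\ell$, this gives
\begin{equation}\label{long}
H({\bf X}\,|\,S)-(1+\kappa)T\ge\ell\big(V_\kappa(h)-2\big).
\end{equation}
Permuting the coordinates of ${\bf X}$ uniformly at random does not decrease $H({\bf X})$. It changes neither $S$ nor the laws of the coordinates. So we may assume that ${\bf X}$ is exchangeable and still satisfies \eqref{tc} and~\eqref{long}.

\head{Step 4.}
Put $S_i:=X_1+\dots+X_i$, $S_0:=0$, and
\[
b_i:=H(X_i\,|\,S_i,X_{i+1},\dots,X_\ell),\qquad\tau_i:=I(X_i;X_{<i}).
\]
By the chain rule, $\sum_ib_i=H({\bf X}\,|\,S)$ and $\sum_i\tau_i=T$. By exchangeability, $0=\tau_1\le\tau_2\le\dots\le\tau_\ell$.

Each $S_{i-1}$ takes at most $e^{h'}$ values, so
\[
b_i-(1+\kappa)\tau_i\le H(X_i\,|\,S_i)-(1+\kappa)I(X_i;S_{i-1})\le V_\kappa(h').
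\]
Use this bound for the $63s$ indices $i>s$ and compare with~\eqref{long}. We find an index $i\le s$ with
\begin{equation}\label{early}
b_i-\tau_i\ge64\big(V_\kappa(h)-2\big)-63V_\kappa(h').
\end{equation}

We now weaken the dependence by conditioning on further coordinates, as in the correlation rounding of Raghavendra and Tan~\cite{rt}. For $j=0,s,\dots,31s$ let $W_j:=(X_{i+1},\dots,X_{i+j})$, with $W_0$ trivial. By exchangeability,
\[
I(X_i;X_{<i}\,|\,W_j)=\tau_{j+i}-\tau_{j+1}.
\]
The sum of these $32$ numbers is at most $\tau_{32s}$, and $\tau_{32s}\le T/(32s)\le2I_0$. The number with $j=0$ equals $\tau_i$. So for some $j$,
\[
I(X_i;S_{i-1}\,|\,W_j)\le\min\{\tau_i,\,I_0/16\}.
\]
Also $H(X_i\,|\,S_i,W_j)\ge b_i$. Hence \eqref{cond} gives
\[
V_{2\kappa}(h')\ge b_i-\tau_i-\kappa I_0/8.
\]
Substituting \eqref{early} and~\eqref{i0} proves~\eqref{rec}.

\head{Step 5.}
Fix $h\ge Q$. For integers $j,k\ge0$ put
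\[
v(j,k):=V_{2^{-j}D}\big((128Q)^kh\big),
\]
and let $\beta:=D\log(128Q)$, $\gamma:=100\beta+200$. By~\eqref{triv}, the function $v(j,k)-\beta k-\gamma j$ attains its maximum at some point $(j,k)$.

Suppose that $j\ge1$ at this point. Then the values $v(j-1,k+1)$, $v(j,k+1)$ and $v(j+1,k)$ exceed $v(j,k)$ by at most $\beta-\gamma$, $\beta$ and $\gamma$ respectively. So \eqref{rec} gives
\[
0\le(\beta-\gamma)+63\beta+\gamma/4+129=-11\beta-21,
\]
which is impossible. Thus $j=0$, and by~\eqref{vd} the maximum is at most $D\log h+\log L+C_D$. Consequently
\[
v(j,0)\le D\log h+\log L+C_D+\gamma j\qquad\text{for all }j\ge0.
\]
Take $j=\lceil\log_2(DQ)\rceil$. By~\eqref{triv},
\[
V_0(h)\le v(j,0)+1\le D\log h+\log L+C_D\log^2(2Q).
\]
Finally, let $\|f\|_2=1$, $r:=\lceil q/2\rceil$ and $h:=rQ$. Lemma~\ref{l3} and~\eqref{v0} give
\[
\|f\|_q^2\le16e^{V_0(rQ)}\le Lq^D\exp\big(C_D\log^2(2Q)\big).
\]
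This proves Theorem~\ref{t2}$'$, and with it Theorem~\ref{t2}. \qed

\section{Applications and open problems}\label{s5}

\noindent{\bf Coefficients in $\ell_s$.}
Theorem~\ref{t2} allows the exponent $s$ of Theorem~B to be replaced by any number less than $2$, for every $p<2$.

\begin{cor}\label{c2}
Let $1\le p<2$, $1\le s<2$, and let $E$ satisfy {\bf(R$_p$)}. Then
\[
\|f\|_q\le C(p,s,M)\,q^{D/2}\|\hat f\|_{\ell_s}
\]
for all $E$-polynomials $f$ and all $q\ge2$.
\end{cor}

\noindent{\bf Proof.}
Order the terms of $f$ by decreasing modulus of the coefficients. Let $f_j$ consist of the terms with numbers in $[2^j,2^{j+1})$. Then $\|f_j\|_2\le2^{j(1/2-1/s)}\|\hat f\|_{\ell_s}$. Apply Theorem~\ref{t2} to each $f_j$ and sum over $j$. \qed

\head{Additive Energy and Dimension.}
For a finite set $A$ in an Abelian group, let $T_k(A)$ be the number of solutions of
\[
a_1+\dots+a_k=a_{k+1}+\dots+a_{2k},\qquad a_i\in A.
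\]
Then $|A|^2\le T_2(A)\le|A|^3$. Known results find subsets of small dimension in sets whose energy $T_2(A)$ is close to the upper bound; see Schoen and Shkredov~\cite{ss} and the references there. The next theorem applies as soon as the energy is slightly above the lower bound.

\begin{thm}\label{t3}
Let $A$ be a set of $N\ge1$ elements of an Abelian group, let $k\ge2$, and write $T_k(A)=(KN)^k$. For every $D\ge1$ there is a non-empty set $B\subset A$ such that
\[
|B|\ge Kk^{-D}\exp\big(-C_D\log^2(2+\log N)\big)\,(1+\dim B)^D.
\]
If $D<2$, the exponential factor can be replaced by a positive constant depending only on $D$.
\end{thm}

\noindent{\bf Proof.}
Regard the group as discrete, and let $\Theta$ be the maximum of $|B|/(1+\dim B)^D$ over all $B\subset A$. By Lemma~\ref{l1}, the set $A$ satisfies {\bf(S)} with $L=C^D\Theta$. For $f=\sum_{a\in A}e_a$ we have $\|f\|_{2k}^2=K\|f\|_2^2$. Now Theorem~\ref{t2}$'$, or \eqref{sharp} when $D<2$, gives the required lower bound for $\Theta$. \qed

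\medskip
For example, fix $\delta>0$ and $D\ge1$. If $N$ is large and $T_2(A)\ge N^{2+\delta}$, then $A$ contains a set $B$ with $|B|\ge N^{\delta/3}$ and $\dim B\le|B|^{1/D}$.

\head{On the Range $4/3\le p<2$.}
I expect that the factor depending on $N$ in Theorem~\ref{t2} can be removed.

\begin{conj}\label{cj}
Theorem~\ref{t1} holds for all $1\le p<2$.
\end{conj}

The restriction $p<4/3$ comes only from the integral in~\eqref{int}. For $D\ge2$ its small values of $y$ really do contribute. To see this, take $E=\{x_i+x'_j:1\le i,j\le n\}$ with independent generators $x_i,x'_j$, and let $P$ be uniform on the points $-x_i$ and $x'_j$. Then $\sum_{a\in E}\phi_{1/2}(P,a)^2=1/4$, although each $\xi_a$ is supported on a set of measure $1/(2n)$. So a proof of Conjecture~\ref{cj} along these lines must allow such contributions and control their sum over all scales of $y$.

The present results concern only the part of Theorem~A that deals with $L_q$ norms. They do not decide whether {\bf(R$_p$)} implies that $E$ is $p$-Sidon when $p>1$. In that direction, Lef\`evre and Rodr\'\i guez-Piazza~\cite{lr} proved that for $p<4/3$ every $p$-Rider set is $s$-Sidon for all $s>p/(2-p)$.

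\end{document}
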